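\documentclass[notitlepage]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newtheorem{remark}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\title{Giant Components in Supercritical Random Subgraphs of Weak Expanders and of F\o lner Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In 2011, Nekrashevych and Pete \cite{NP} asked whether every amenable transitive graph has a F\o lner sequence in which supercritical percolation has a unique giant component, of the same density as the infinite cluster. We prove that it does. One sequence works for all $p>p_c$, and all the other components have polylogarithmic order. We derive this from a local criterion for the emergence of a giant in bounded degree graphs, which needs no symmetry and only an isoperimetric inequality $|\partial X|\ge a|X|^\alpha$ with some $\alpha>0$. The same argument extends the slab theorem of Grimmett and Marstrand to amenable transitive graphs.
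\end{abstract}

\section{Introduction}
In bond percolation on a graph $G$, each edge is declared open with probability $p$, independently of the others, and $G_p$ denotes the subgraph of open edges. When $G$ is finite one looks for a \textit{giant component}, containing a positive fraction of the vertices. When $G$ is infinite one looks for an infinite component, and the threshold for its appearance is denoted by $p_c(G)$. See \cite{LP,Pete} for background. This paper concerns the passage from the infinite setting to the finite one.

Throughout, transitive graphs are infinite, connected and locally finite, unless stated otherwise. Such a graph is \textit{amenable} if it has a \textit{F\o lner sequence}, that is, finite vertex sets $F_n$ whose edge boundaries satisfy $|\partial F_n|/|F_n|\to0$. For amenable $G$ and $p>p_c$, almost surely $G_p$ has exactly one infinite component $C_\infty$ \cite{BK,GKN}. We write $\theta(p)$ for the probability that a given vertex belongs to it.

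About $\theta(p)|F_n|$ vertices of $F_n$ lie in $C_\infty$, but they need not be connected to each other inside $F_n$. In a very long and thin rectangle in $\mathbb Z^2$, for instance, they fall into many small pieces. In a large cube in $\mathbb Z^d$, on the other hand, almost all of them lie in one component \cite{PP,Pis}. For $d\ge3$ this rests on the theorem of Grimmett and Marstrand \cite{GM}, and it is the basis of renormalisation in the supercritical phase. In their study of renormalisation on groups, Nekrashevych and Pete asked whether every amenable graph has sets that play the role of cubes (see also \cite{Pete}). Let $c_i(\cdot)$ denote the order of the $i$-th largest component.

\begin{question}[\cite{NP}]\label{q}
Let $G$ be an amenable transitive graph and let $p>p_c(G)$. Is there a F\o lner sequence of connected sets $F_n$, increasing to $V(G)$, such that almost surely
\[
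\frac{c_2(F_n\cap C_\infty)}{c_1(F_n\cap C_\infty)}\to0
\qquad\text{and}\qquad
\frac{c_1(F_n\cap C_\infty)}{|F_n|}\to\theta(p)\,?
\]
\end{question}

For graphs of polynomial growth, a positive answer can be deduced from the local uniqueness estimates of Contreras, Martineau and Tassion \cite{CMT}; see \cite{MK} for related work on long-range percolation. We know of no general answer beyond polynomial growth. The giant is well understood in expanders \cite{ABS,BNP,ABSa,KLS} and in finite transitive graphs \cite{EH1,Easo}, but F\o lner sets have Cheeger constant tending to zero and need not have any symmetry. Recently, Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST} proved supercritical sharpness on all transitive graphs, and anchored isoperimetry followed in \cite{DLRSV}. Those theorems concern connections to infinity in the whole graph, whereas Question \ref{q} asks for connections that stay inside a prescribed finite set.

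We answer Question \ref{q} affirmatively for every amenable transitive graph.

We need a little notation. We write $\partial_GX$ for the set of edges of $G$ leaving $X$, and $B(v,r)$ for the ball of radius $r$ around $v$. The two largest components of a finite graph are $L_1$ and $L_2$. A transitive graph with $p_c<1$ has a \textit{growth degree} $d=\lim_r\ln|B(v,r)|/\ln r\in\{2,3,\dots,\infty\}$, and we read $\frac d{d-1}$ as $1$ when $d=\infty$.

\begin{theorem}\label{folner}
Let $G$ be an amenable transitive graph with $p_c(G)<1$ and growth degree $d$. There is a F\o lner sequence of connected sets $F_1\subseteq F_2\subseteq\cdots$ with union $V(G)$ such that for every $p>p_c(G)$, almost surely:
\begin{enumerate}
\item $L_1(G_p[F_n])\subseteq C_\infty$ for all large $n$, and $|L_1(G_p[F_n])|=(\theta(p)+o(1))|F_n|$;
\item $|L_2(G_p[F_n])|\le(\ln|F_n|)^{\frac d{d-1}+o(1)}$.
\end{enumerate}
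\end{theorem}

\begin{remark}
The exponent in the second part is the familiar one for cubes in $\mathbb Z^d$. For $d=\infty$ and $p<1$ it cannot be lowered. Indeed, for small $c>0$ the set $F_n$ contains $|F_n|^{1/2}$ disjoint, pairwise non-adjacent connected sets of order $\lfloor c\ln|F_n|\rfloor$. Each is a component with probability at least $|F_n|^{-1/4}$, independently of the others.
\end{remark}

Theorem \ref{folner} comes from a result on finite graphs. For $a,\alpha\in(0,1]$, call a connected graph $H$, finite or infinite, an \textit{$(a,\alpha)$-expander} if
\[
|\partial_HX|\ge a|X|^\alpha\qquad\text{for every finite $X\subseteq V(H)$ with $|X|\le|V(H)|/2$.}
\]
Let $C^p(S)$ be the union of the components of $H_p$ that meet $S$. The hypothesis below involves only neighbourhoods of bounded radius.

\begin{theorem}\label{criterion}
For every $\epsilon>0$ there is $\delta>0$ such that for all $\Delta,a,\alpha,s$ there are $M,C,c>0$ with the following property. Let $H$ be a finite $(a,\alpha)$-expander on $N\ge s$ vertices, with maximum degree at most $\Delta$. Let $0<p\le1-\epsilon$, and suppose that
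\[
P\left[|C^p(S)|<M\right]\le\delta\qquad\text{for every connected set $S$ of $s$ vertices.}
\]
Then for every $q\in[p+\epsilon,1]$:
\begin{enumerate}
\item for every vertex $v$ and every $m\ge1$,
\[
P\left[v\notin L_1(H_q),\ |C^q(v)|\ge m\right]\le Ce^{-cm^\alpha}+Ce^{-N^c};
\]
\item with probability at least $1-C/N$, we have $|L_2(H_q)|\le C(\ln N)^{1/\alpha}$, and every set $W$ that is connected in $H_q$ and has $C(\ln N)^{1/\alpha}\le|W|\le N^{\alpha/4}$ satisfies
\[
|\partial_{H_q}W|\ge\frac{c|W|^\alpha}{\ln|W|}.
\]
\end{enumerate}
\end{theorem}

When $\alpha=1$, one round of sprinkling merges components of large constant order into a giant \cite{AKS,ABS}. When $\alpha<1$ that argument fails: there are exponentially many ways to split these components into two classes, and possibly only $O(N^\alpha)$ disjoint paths between the classes.

The proof also applies to infinite graphs. For a subgraph $F$ of $G$, let $F^{+r}$ be the subgraph of $G$ induced by the vertices within distance $r$ of $F$.

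\begin{theorem}\label{slab}
Let $G$ be an amenable transitive graph, and let $F$ be an infinite subgraph that is an $(a,\alpha)$-expander for some $a,\alpha>0$. Then
\[
\lim_{r\to\infty}p_c(F^{+r})=p_c(G).
\]
\end{theorem}

For a coordinate plane in $\mathbb Z^d$ this is the slab theorem of \cite{GM}, of which \cite{DERST} gives another proof.

Our approach resembles the thinning argument of Diskin and Krivelevich \cite[Lemma 3.1]{DK}, which we use for the expansion bound in Theorem \ref{criterion}. To rule out an unwanted connected set of order $k$, they isolate it by a random perturbation. The price is exponential in $k$ with a very small rate, while an isolated set of that order in the thinned graph is far less likely still. In a weak expander the gain is only $\exp(-ck^\alpha)$, and we make our comparison one scale at a time. If components are known to reach order $M$, we isolate the set from a random set of vertices of density about $1/M$, at the price $\exp(-O(k/M))$. In a thinned graph, the components of those vertices take the place of the giant. This excludes components of order between $M$ and $M^{1+\kappa}$, for a fixed $\kappa>0$, and we repeat.

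The gain at each scale is obtained by adapting the midpoint and seed argument of \cite{DERST} (see also \cite{EST}) and an inequality from \cite{Hut,DERST}. Random sets of target vertices are the ghost fields of \cite{AB}. Easo and Hutchcroft \cite{EH2} used them in a multi-scale sprinkling argument to prove the locality of $p_c$ for transitive graphs.

Section 2 contains the geometric lemmas and the key comparison, Lemma \ref{key}. We prove Theorem \ref{criterion} in Section 3, Theorem \ref{slab} in Section 4, and Theorem \ref{folner} in Section 5.

\section{Auxiliary Lemmas}
We couple all densities by giving the edges independent uniform labels in $[0,1]$. An edge is \textit{$p$-open} if its label is at most $p$. We write $e(X,Y)$ for the number of edges between disjoint sets $X$ and $Y$. All degrees are at most $\Delta$, where $\Delta\ge2$.

We quote two results. The first combines the theorems of Gromov and Trofimov on growth with the Coulhon--Saloff-Coste inequality (see \cite{LP,Woess}).

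\begin{lemma}\label{iso}
Let $G$ be a transitive graph with $p_c(G)<1$ and growth degree $d$. Let $\alpha\in(0,1)$ satisfy $\alpha\le1-1/d$. There is $c_0\in(0,1]$ such that $|\partial_GX|\ge c_0|X|^\alpha$ for all finite $X$.
\end{lemma}

\begin{lemma}[{\cite[Theorem 1]{DERST}}]\label{sharp}
Let $G$ be a transitive graph and let $p>p_c(G)$. There is $c>0$ such that $P[m\le|C^p(v)|<\infty]\le e^{-c\Phi(m)}$ for all $m\ge1$, where $\Phi(m)=\min\{|\partial_GX|:m\le|X|<\infty\}$.
\end{lemma}

Next we find F\o lner sets that are weak expanders, with constants that do not deteriorate. Taking a minimal set with a concave correction term is in the spirit of Koml\'os and Szemer\'edi \cite{KS}; see \cite{LG} for the connectivity of optimal F\o lner sets.

\begin{lemma}\label{core}
Let $G$ and $\alpha$ be as in Lemma \ref{iso}, with $G$ amenable. There is $a>0$ such that for every $\beta>0$ there is a finite non-empty set $A$ with $|\partial_GA|\le2\beta|A|$ for which $G[A]$ is an $(a,\alpha)$-expander.
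\end{lemma}
\begin{proof}
By amenability, there is a finite non-empty set $A$ with
\[
|\partial_GA|\le\beta|A|+\tfrac{c_0}2|A|^\alpha.
\]
Take a smallest one. The last term is at most $|\partial_GA|/2$, so $|\partial_GA|\le2\beta|A|$. If $A$ is partitioned into non-empty sets $X,Y$ with $|X|\le|Y|$, then both violate the displayed inequality. Hence, by concavity,
\[
2e(X,Y)=|\partial_GX|+|\partial_GY|-|\partial_GA|
\ge\tfrac{c_0}2\left(|X|^\alpha+|Y|^\alpha-|A|^\alpha\right)
\ge\tfrac{c_0}2(2-2^\alpha)|X|^\alpha.\qedhere
\]
\end{proof}

\begin{lemma}\label{thick}
Let $F$ be a finite $(a,\alpha)$-expander contained in a transitive graph $G$. Then $F^{+r}$ is an $(a',\alpha)$-expander, where $a'>0$ depends only on $G,a,\alpha,r$.
\end{lemma}
\begin{proof}
Let $u=|B(v,r)|$. For every vertex of $F^{+r}$ fix a shortest path to $F$; it lies in $F^{+r}$. Partition $V(F^{+r})$ into $X,Y$ with $|X|\le|Y|$. We may assume that $e(X,Y)<|X|/(4u)$. At most $2u\cdot e(X,Y)<|X|/2$ of the fixed paths then cross the partition. At most $u$ paths end at any one vertex, so both $X$ and $Y$ contain at least $|X|/(2u)$ vertices of $F$. Therefore $e(X,Y)\ge a(|X|/(2u))^\alpha$.
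\end{proof}

We turn to the probabilistic lemmas. Let $H$ be a finite or countable graph and let $F$ be a connected subgraph. Percolation takes place on $H$, but we measure sets by
\[
\|W\|:=|W\cap V(F)|.
\]
For disjoint $L,R\subseteq V(H)$, let $\lambda(L,R)$ be the largest number of edge-disjoint paths in $F$ from $L$ to $R$. If $F$ is a finite $(a,\alpha)$-expander, Menger's theorem gives
\begin{equation}\label{menger}
\lambda(L,R)\ge a\min\{\|L\|,\|R\|\}^\alpha.
\end{equation}
If $H$ is infinite, we assume in Lemmas \ref{twoset}, \ref{key} and \ref{gap} that all components are almost surely finite at the densities involved.

An \textit{$s$-patch} is a set of $s$ vertices that is connected in $F$. Put
\[
\delta(\sigma)=\frac{\sigma^{\lceil4/\sigma\rceil}}{50},\qquad b=2\Delta s^2,\qquad\gamma(\sigma,s)=\sigma^{4b}.
\]
We call the pair $(F,H)$ \textit{$(p,\sigma,s,M)$-good} if $p+3\sigma\le1$, $s\le|V(F)|$, and
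\[
P\left[\|C^p(S)\|<M\right]\le\delta(\sigma)\qquad\text{for every $s$-patch $S$.}
\]
The following lemma is a local and quantitative version of the main argument of \cite{DERST}.

\begin{lemma}\label{twoset}
Let $(F,H)$ be $(p,\sigma,s,M)$-good. Let $L,R\subseteq V(H)$ be disjoint, and let $U=V(H)\setminus(L\cup R)$. Open the edges independently, those inside $U$ with probability at least $p+2\sigma$ and those in $\partial_HL\cup\partial_HR$ with probability at least $2\sigma$. Independently, put each vertex of $U\cap V(F)$ in a set $\Gamma$ with probability $1-e^{-4/M}$. Then
\[
P\left[\text{no open path joins $L$ to $R\cup\Gamma$}\right]\le\exp\left(-\sigma^{3b}\lambda(L,R)\right).
\]
\end{lemma}
\begin{proof}
Take a maximal family of disjoint $s$-patches. Each component of the rest of $F$ has fewer than $s$ vertices, and we attach it to an adjacent patch. This partitions $V(F)$ into connected \textit{cells}, each containing an $s$-patch and having at most $b$ vertices.

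For a finite family $D$ of cells, consider three independent random sets of edges:
\begin{itemize}
\item $\omega$, of density $p$, on the edges inside $U$;
\item $\xi$, of density $\sigma$, on the edges with at least one endpoint in $U$;
\item $\zeta$, of density $\sigma$, on the edges with no endpoint in a cell of $D$.
\end{itemize}
Let $g(L,R,D)$ be the probability that $\omega\cup\xi\cup\zeta$ has no path from $L$ to $R\cup\Gamma$. Edges inside $L$ or inside $R$ do not affect this event, so the probability in the lemma is at most $g(L,R,\varnothing)$. Let $c_1=\sigma^{2b}/(4\Delta b)$. As $\sigma\le1/3$ and $4\Delta b\le2b^2\le3^b$, we have $c_1\ge\sigma^{3b}$. It therefore suffices to prove the following, for all $L,R,D$:
\begin{quote}
if $F$ contains at least $n$ edge-disjoint paths from $L$ to $R$ that avoid the cells of $D$, then $g(L,R,D)\le e^{-c_1n}$.
\end{quote}
This is trivial for $n\le0$, and we use induction on $n$.

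For a finite union of cells $B$, let $K=K(B)$ be the set of vertices joined to $B\cap U$ in $\omega$, and define
\[
w_L(B)=\mathbf 1_{\{B\cap L=\varnothing\}}(1-\sigma)^{e(K,L)},\qquad
w_R(B)=\mathbf 1_{\{B\cap R=\varnothing\}}(1-\sigma)^{e(K,R)}e^{-4\|K\|/M}.
\]
Both are decreasing in $\omega$ and in $B$. Let $B$ be a single cell contained in $U$, and let $t=\lceil4/\sigma\rceil$. Extend $\omega$ to a copy of $H_p$. If all edges between $K$ and $L\cup R$ are closed in it, then $K=C^p(B)$. Since $1-p\ge\sigma$, goodness gives
\[
\sigma^t\,P\left[e(K,L\cup R)<t,\ \|K\|<M\right]\le\delta(\sigma).
\]
By Harris' inequality,
\[
\E w_L(B)\cdot\E w_R(B)\le\E\left[w_L(B)w_R(B)\right]\le(1-\sigma)^t+e^{-4}+\tfrac1{50}<\tfrac1{16}.
\]
For a cell that meets $L\cup R$, the left-hand side is zero. Thus every cell has $\E w_L\le1/4$ or $\E w_R\le1/4$.

Follow one of the $n$ paths. Its first cell has $w_L=0$ and its last cell has $w_R=0$. It therefore meets two cells, equal or adjacent in $F$, whose union $B$ satisfies
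\begin{equation}\label{mid}
\E w_L(B)\le\tfrac14\qquad\text{and}\qquad\E w_R(B)\le\tfrac14.
\end{equation}
Add these cells to $D$, obtaining $D'$. At least $n-2\Delta b$ of the paths avoid the cells of $D'$. By induction, $g(L',R',D')\le g^*:=e^{-c_1(n-2\Delta b)}$ for all disjoint $L'\supseteq L$ and $R'\supseteq R$.

Expose $\zeta$ on a fixed spanning tree of $B$. The whole tree lies in $\zeta$ with some probability $\pi\ge\sigma^{2b}$. If it does not, the conditional probability that $L$ is not joined to $R\cup\Gamma$ is at most $g(L,R,D')\le g^*$.

If it does, expose $K=K(B)$. This reveals nothing about $\omega$ inside $U\setminus K$. The set $B\cup K$ is now connected by open edges. So if $L$ is not joined to $R\cup\Gamma$, one of two events occurs.
\begin{enumerate}
\item $B\cup K$ is not joined to $R\cup\Gamma$ either. Then $B\cap R=\varnothing$, no edge between $K$ and $R$ is in $\xi$, $K\cap\Gamma=\varnothing$, and $L\cup K$ is not joined to $R\cup(\Gamma\setminus K)$. The model defining $g(L\cup K,R,D')$ uses neither those edges of $\xi$ nor $\Gamma\cap K$. The conditional probability is thus at most $w_R(B)\,g(L\cup K,R,D')$.
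\item $B\cup K$ is not joined to $L$ either. Then $B\cap L=\varnothing$, no edge between $K$ and $L$ is in $\xi$, and $L$ is not joined to $R\cup K\cup\Gamma$. In the same way, the conditional probability is at most $w_L(B)\,g(L,R\cup K,D')$.
\end{enumerate}
Averaging over $K$ and using \eqref{mid}, we conclude that
\[
g(L,R,D)\le\left(1-\pi+\tfrac\pi2\right)g^*\le e^{-\sigma^{2b}/2}g^*=e^{-c_1n}.\qedhere
\]
\end{proof}

We can now compare a component of $H_q$ with the thinned graph. The negative term in the exponent below is the price of isolating the component, and the positive term is the gain.

\begin{lemma}\label{key}
Let $(F,H)$ be $(p,\sigma,s,M)$-good, let $\gamma=\gamma(\sigma,s)$, and let $q\in[p+3\sigma,1]$. For all $S,T\subseteq V(H)$ with $S$ finite,
\[
\E\left[\exp\left(\gamma\lambda\big(C^q(S),C^p(T)\big)-\frac{4\|C^q(S)\|}M\right);\ C^q(S)\cap T=\varnothing\right]\le1.
\]
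\end{lemma}
\begin{proof}
We condition on $R=C^p(T)$ throughout. The labels of the edges not inside $R$ remain independent. They are uniform in $(p,1]$ on $\partial_HR$ and uniform in $[0,1]$ elsewhere. Note that $C^q(S)$ avoids $T$ if and only if it avoids $R$. Let $p'=p+2\sigma$, and let $\Gamma$ contain each vertex of $F$ independently with probability $1-e^{-4/M}$.

For a finite set $W$ disjoint from $R$, let $\Psi(W)$ count the edges of $\partial_HW$ whose outer endpoint is joined to $R\cup(\Gamma\setminus W)$ by a $p'$-open path in $H-W$. If none of these edges is $p'$-open, then $W$ is not joined to $R\cup(\Gamma\setminus W)$ in $H_{p'}$. Each of them fails to be $p'$-open with probability at least $\sigma$. By Jensen's inequality and Lemma \ref{twoset},
\[
\sigma^{\E\Psi(W)}\le\E\sigma^{\Psi(W)}\le\exp\left(-\sigma^{3b}\lambda(W,R)\right).
\]
As $\ln(1/\sigma)\le1/\sigma$, it follows that
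\begin{equation}\label{touch}
\sigma\,\E\Psi(W)\ge\sigma^{3b+2}\lambda(W,R)\ge\gamma\lambda(W,R).
\end{equation}

Let $\mathcal B$ be the event that $C^q(S)$ avoids $R\cup\Gamma$. We estimate $I=\E[e^{\sigma\Psi(C^q(S))};\mathcal B]$ in two ways.

First expose $\Gamma$ and the set $Z=C^{p'}(R\cup\Gamma)$ in the thinned graph. If $Z$ meets $S$, then $\mathcal B$ fails. Otherwise expose the union $W'$ of the components of $H_q-Z$ that meet $S$, and let $\tau=e(W',Z)$. The labels of these $\tau$ edges are independent and uniform in $(p',1]$. The event $\mathcal B$ requires all of them to exceed $q$, which has probability at most $e^{-\sigma\tau}$. On $\mathcal B$ we have $C^q(S)=W'$ and $\Psi(W')=\tau$. Hence $I\le1$.

Second, the event $\{C^q(S)=W,\ \Gamma\cap W=\varnothing\}$ depends only on the vertices of $W$ and the edges touching $W$, so it is independent of $\Psi(W)$. Summing over the finite sets $W$ disjoint from $R$,
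\[
I=\sum_WP\left[C^q(S)=W\right]e^{-4\|W\|/M}\,\E e^{\sigma\Psi(W)}
\ge\sum_WP\left[C^q(S)=W\right]e^{\gamma\lambda(W,R)-4\|W\|/M},
\]
by Jensen's inequality and \eqref{touch}. It remains to average over $R$.
\end{proof}

\section{The Giant in Weak Expanders}
In this section $F\subseteq H$ is an $(a,\alpha)$-expander on $N\le\infty$ vertices, and
\[
\eta=\alpha/4,\qquad\kappa=\alpha^2/16.
\]
We first use Lemma \ref{key} to find a gap in the possible orders of components (Lemma \ref{gap}). Iterating, we show that components of large constant order grow to order $N^{1-\eta}$ (Lemma \ref{growth}). One more application of Lemma \ref{key} merges them and gives Theorem \ref{criterion}.

\begin{lemma}\label{gap}
Let $(F,H)$ be $(p,\sigma,s,M)$-good, with $8\le M\le N/2$, and let $q\in[p+3\sigma,1]$. For every finite set $S$ and every integer $m\le N/2$,
\[
P\left[\|C^q(S)\|=m\right]\le2\exp\left(\frac{8m}M-a\gamma(\sigma,s)\min\left\{m,\frac NM\right\}^\alpha\right).
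\]
\end{lemma}
\begin{proof}
Let $T$ contain each vertex of $F$ independently with probability $1-e^{-4/M}\ge3/M$. Fix a finite set $W$ with $\|W\|=m$. Then $T\cap W=\varnothing$ with probability $e^{-4m/M}$. We claim that, given this, with probability at least $1/2$,
\begin{equation}\label{paths}
\lambda(W,T)\ge a\min\{m,N/M\}^\alpha.
\end{equation}
If $N<\infty$, then $|T|$ is conditionally binomial with mean at least $3N/(2M)$. Its median is at least $\lfloor3N/(2M)\rfloor\ge N/M$, and we apply \eqref{menger}. If $N=\infty$, then only countably many subsets of $V(F)$ have a finite boundary in $F$, and almost surely $T$ meets every infinite one. Any finite cut in $F$ between $W$ and $T$ then contains the boundary of a finite superset of $W\cap V(F)$, and \eqref{paths} follows from Menger's theorem.

Since $C^p(T)\supseteq T$, averaging Lemma \ref{key} over $T$ gives
\[
P\left[\|C^q(S)\|=m\right]\cdot\tfrac12e^{-4m/M}\cdot\exp\left(a\gamma(\sigma,s)\min\{m,N/M\}^\alpha-\frac{4m}M\right)\le1.\qedhere
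\]
\end{proof}

In the iteration the increments of the density must be summable. This forces us to use larger and larger patches, so we keep track of starting sets of all sizes.

\begin{lemma}\label{growth}
For all $\epsilon,\Delta,a,\alpha,s$ there are $M_0$ and $C$ such that the following holds whenever $p+\epsilon\le1$ and $(F,H)$ is $(p,\epsilon/6,s,M_0)$-good.
\begin{enumerate}
\item If $N<\infty$, then for every non-empty $S\subseteq V(F)$,
\[
P\left[\|C^{p+\epsilon}(S)\|<N^{1-\eta}\right]\le C\exp\left(-|S|^{\kappa/2}\right).
\]
\item If $N=\infty$, then $H_{p+\epsilon}$ has an infinite component with positive probability.
\end{enumerate}
\end{lemma}
\begin{proof}
If $N=\infty$, assume for contradiction that all components of $H_{p+\epsilon}$ are almost surely finite. If $N<\infty$, we will only use the lemma for finite $H$, and we make the same assumption. Let
\[
\sigma_j=\frac\epsilon{6(j+1)^2},\qquad p_0=p,\qquad p_{j+1}=p_j+3\sigma_j,
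\]
so that $p_j<p+\epsilon$ for all $j$. Let $s_0=s$ and $\gamma_0=\gamma(\sigma_0,s_0)$. Choose $C_0$ such that for all $k\ge1$,
\begin{equation}\label{czero}
\sum_{m\ge k}2\exp\left(8-a\gamma_0m^{4\kappa}\right)\le C_0\exp\left(-k^{\kappa/2}\right).
\end{equation}
For $j\ge1$, let $s_j$ be the least positive integer with $(C_0+2)\exp(-s_j^{\kappa/2})\le\delta(\sigma_j)$, and let $\gamma_j=\gamma(\sigma_j,s_j)$. Both $s_j$ and $\ln(1/\gamma_j)$ are bounded by a polynomial in $j$.

Only now do we choose $M_0$. We set $M_{j+1}=M_j^{1+\kappa}$, so that $\ln M_j=(1+\kappa)^j\ln M_0$. If $M_0$ is large enough, then for all $j\ge0$,
\begin{equation}\label{scales}
M_j\ge s_j,\qquad a\gamma_j\ge M_j^{-\kappa},\qquad\sum_{i\ge j}e^{-M_i^\kappa}\le2e^{-M_j^\kappa}.
\end{equation}
We prove by induction on $j\ge1$ that if $M_{j-1}\le N^{1-\eta}$, then
\begin{equation}\label{ind}
P\left[\|C^{p_j}(S)\|<M_j\right]\le(C_0+2)\exp\left(-|S|^{\kappa/2}\right)
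\end{equation}
for every finite non-empty $S\subseteq V(F)$.

Let $0\le i<j$. The pair $(F,H)$ is $(p_i,\sigma_i,s_i,M_i)$-good: for $i=0$ by assumption, and for $i\ge1$ by induction and the choice of $s_i$. Moreover, $N/M_i\ge M_i^\eta$ and $M_{i+1}\le N^{1-\eta/2}\le N/2$. As $\eta\alpha=4\kappa$, Lemma \ref{gap} and \eqref{scales} give, for large $M_0$,
\begin{equation}\label{step}
P\left[M_i\le\|C^{p_{i+1}}(S)\|<M_{i+1}\right]\le2M_{i+1}\exp\left(8M_i^\kappa-M_i^{3\kappa}\right)\le e^{-M_i^\kappa}.
\end{equation}

If $|S|\ge M_j$, then \eqref{ind} is trivial. Suppose that $M_l\le|S|<M_{l+1}$ for some $0\le l<j$. The sets $C^{p_i}(S)$ contain $S$ and increase with $i$. So if $\|C^{p_j}(S)\|<M_j$, then the event in \eqref{step} occurs for some $l\le i<j$. This has probability at most $2e^{-M_l^\kappa}\le2\exp(-|S|^{\kappa/2})$.

Finally, suppose that $|S|<M_0$. For $m<M_0$ we have $\min\{m,N/M_0\}\ge m^\eta$. By Lemma \ref{gap} and \eqref{czero},
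\[
P\left[\|C^{p_1}(S)\|<M_0\right]\le C_0\exp\left(-|S|^{\kappa/2}\right).
\]
Outside this event we argue as before, with $l=0$. This proves \eqref{ind}.

If $N<\infty$ and $N^{1-\eta}\ge M_0$, apply \eqref{ind} to the first $j$ with $M_j>N^{1-\eta}$. If $N^{1-\eta}<M_0$, then $|S|\le M_0^2$ and the claim holds for large $C$. If $N=\infty$, letting $j\to\infty$ in \eqref{ind} shows that $C^{p+\epsilon}(S)$ is infinite with positive probability for a large finite set $S$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Take $F=H$ and $\delta=\delta(\epsilon/12)$, and let $M$ be the constant $M_0$ of Lemma \ref{growth}, applied with $\epsilon/2$. By enlarging $C$, we may assume that $N$ is large. Put $p_*=p+\epsilon/2$ and $M_*=N^{1-\eta}$. By Lemma \ref{growth}, the pair $(H,H)$ is $(p_*,\epsilon/12,s_*,M_*)$-good for some constant $s_*$. Let $c_*=a\gamma(\epsilon/12,s_*)$. Lemma \ref{gap} shows that for all $q'\in[p+3\epsilon/4,1]$, all $v$ and all $m\le M_*$,
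\begin{equation}\label{final}
P\left[|C^{q'}(v)|=m\right]\le2e^8\exp\left(-c_*\min\{m,N^\eta\}^\alpha\right).
\end{equation}

Apply Lemma \ref{growth} to a set of $\lfloor N^\eta\rfloor$ vertices. With probability at least $1-Ce^{-N^c}$, some component of $H_{p_*}$ has order at least $N^{1-2\eta}\ge\sqrt N$. By Lemma \ref{key} and \eqref{menger}, for any two vertices $x,y$,
\[
P\left[y\notin C^q(x),\ |C^q(x)|\ge\sqrt N,\ |C^{p_*}(y)|\ge\sqrt N\right]\le\exp\left(4N^{\alpha/4}-c_*N^{\alpha/2}\right).
\]
We sum over $x,y$ and adjust the constants. With probability at least $1-Ce^{-N^c}$, exactly one component of $H_q$ has order at least $\sqrt N$. Since $\sqrt N\le M_*$, summing \eqref{final} over the orders between $m$ and $\sqrt N$ proves the first part. The bound on $|L_2|$ follows by a union bound over $v$.

For the expansion we thin as in \cite{DK}. Let $C(\ln N)^{1/\alpha}\le m\le N^\eta$ and $k=c_*m^\alpha/(2\ln m)$. Let $\mathcal A_m$ be the event that some set of $m$ vertices is connected in $H_q$ and has at most $k$ boundary edges in $H_q$. Delete each edge of $H_q$ independently with probability $1/m$. The result is distributed as $H_{q'}$, where $q'=q(1-1/m)\ge p+3\epsilon/4$. Given $\mathcal A_m$, a chosen such set keeps a spanning tree and loses its boundary with probability at least $m^{-k}/e$, and it then becomes a component. By \eqref{final},
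\[
P[\mathcal A_m]\le e\,m^k\cdot2e^8Ne^{-c_*m^\alpha}=2e^9Ne^{-c_*m^\alpha/2}\le N^{-2}
\]
if $C$ is large. We finish by summing over $m$.
\end{proof}

\section{Percolation in Thickened Subgraphs}
In an amenable graph, the uniqueness of the infinite component makes every sufficiently thick neighbourhood of a large connected subgraph good. It is important that $s$ does not depend on $M$.

\begin{lemma}\label{local}
Let $G$ be an amenable transitive graph, let $p>p_c(G)$ and let $\delta>0$. There is $s$ such that for every $M$ there is $r\ge s$ with the following property. If $F$ is a connected subgraph of $G$ with at least $r$ vertices, then in $H=F^{+r}$ every $s$-patch $S$ satisfies $P[\|C^p(S)\|<M]\le\delta$.
\end{lemma}
\begin{proof}
We first note that $P[X\cap C_\infty=\varnothing]\to0$ as $|X|\to\infty$, uniformly in $X$. Indeed, given $k$ and $\ell$, every large enough $X$ contains $k$ vertices at pairwise distances greater than $2\ell$. The events that their components in $G_p$ have order at least $\ell$ are independent. Hence
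\[
P[X\cap C_\infty=\varnothing]\le(1-\theta(p))^k+k\,P\left[\ell\le|C^p(v)|<\infty\right],
\]
where $C^p(v)$ is taken in $G$. This is small if we choose first $k$ and then $\ell$ large.

We may assume that $M$ is an integer. Choose $s$ so that every set of $s$ vertices misses $C_\infty$ with probability at most $\delta/3$. Choose $s'$ in the same way for the bound $\delta/(3M)$, and let $t=\max\{s,Ms'\}$. Since $C_\infty$ is connected, there is $r\ge t$ such that with probability at least $1-\delta/3$, all vertices of $C_\infty\cap B(v,t)$ are joined by open paths inside $B(v,r)$.

Let $S$ be an $s$-patch and let $v\in S$. Extend $S$ to a $t$-patch $S'$, which lies in $B(v,t)$ and contains $M$ disjoint sets of $s'$ vertices. With probability at least $1-\delta$, the set $S$ meets $C_\infty$, at least $M$ vertices of $S'$ lie in $C_\infty$, and all vertices of $S'\cap C_\infty$ are joined inside $B(v,r)\subseteq V(H)$. In that case $\|C^p(S)\|\ge M$.
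\end{proof}

\begin{proof}[Proof of Theorem \ref{slab}]
The sequence $p_c(F^{+r})$ is non-increasing and at least $p_c(G)$, so we may assume that $p_c(G)<1$. Let $p_c(G)<p<p+\epsilon\le1$. Take $s$ from Lemma \ref{local} with $\delta=\delta(\epsilon/6)$, then $M_0$ from Lemma \ref{growth}, and then $r$ from Lemma \ref{local}. The pair $(F,F^{+r})$ is $(p,\epsilon/6,s,M_0)$-good. By Lemma \ref{growth}, $p_c(F^{+r})\le p+\epsilon$.
\end{proof}

\section{The Giant in F\o lner Sets}
Our F\o lner sets are neighbourhoods of the sets given by Lemma \ref{core}. To apply Theorem \ref{criterion} to them, we must verify its hypothesis up to the boundary.

\begin{lemma}\label{sets}
Let $G$ and $\alpha$ be as in Lemma \ref{core}, and let $q_0\in(p_c(G),1)$. There are $C,c>0$ and finite connected sets $W$, with $|\partial_GW|/|W|$ arbitrarily small, such that $H=G[W]$ satisfies both conclusions of Theorem \ref{criterion} for every $q\in[q_0,1]$.
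\end{lemma}
\begin{proof}
Let $\epsilon=(q_0-p_c)/4$ and $p=p_c+\epsilon$. Let $a$ be given by Lemma \ref{core}, and choose $s,M_0,r$ as in the proof of Theorem \ref{slab}. For small $\beta>0$, take $A$ from Lemma \ref{core}, and let $F=G[A]$, $H=F^{+r}$ and $W=V(H)$. None of the constants below depends on $\beta$. We have
\[
|A|\ge\frac1{2\beta},\qquad|\partial_GW|\le\Delta|W\setminus A|\le\Delta|B(v,r)|\cdot2\beta|W|.
\]
By Lemma \ref{thick}, $H$ is an $(a',\alpha)$-expander. If $\beta$ is small, then $(F,H)$ is $(p,\epsilon/6,s,M_0)$-good by Lemma \ref{local}. Let $\delta$ be the constant of Theorem \ref{criterion} for this $\epsilon$. By Lemma \ref{growth}, there is $k$ such that every $X\subseteq A$ with $|X|\ge k$ satisfies, in $H$,
\begin{equation}\label{fromcore}
P\left[|C^{p+\epsilon}(X)|<|A|^{1-\eta}\right]\le\delta/2.
\end{equation}

Let $S\subseteq W$ have $s'$ vertices. It contains at least $s'/|B(v,2r)|$ vertices at pairwise distances greater than $2r$. Shortest paths from these vertices to $A$ are disjoint, lie in $H$, and have length at most $r$. In $H_\epsilon$ they are open independently, each with probability at least $\epsilon^r$. So if $s'$ is a large enough constant, then with probability at least $1-\delta/2$ the set $S$ is joined in $H_\epsilon$ to at least $k$ vertices of $A$. The graph $H_{p+2\epsilon}$ dominates the union of independent copies of $H_\epsilon$ and $H_{p+\epsilon}$. Hence, by \eqref{fromcore},
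\[
P\left[|C^{p+2\epsilon}(S)|<|A|^{1-\eta}\right]\le\delta.
\]
For small $\beta$, we have $|W|\ge s'$, and $|A|^{1-\eta}$ exceeds the constant $M$ of Theorem \ref{criterion} for $\epsilon,\Delta,a',\alpha,s'$. That theorem now applies at density $p+2\epsilon$, and its conclusions hold for all $q\ge p+3\epsilon=q_0$.
\end{proof}

A diagonal choice now produces one sequence for all densities.

\begin{proof}[Proof of Theorem \ref{folner}]
Fix a vertex $o$ and a sequence $q_n\in(p_c,1)$ decreasing to $p_c$. Let $\alpha_n=1-1/d$ if $d<\infty$, and $\alpha_n=n/(n+1)$ otherwise. Let $C_n,c_n$ be the constants of Lemma \ref{sets} for $\alpha_n$ and $q_n$.

Set $F_0=\{o\}$. Given $F_{n-1}$, choose an integer $m_n\ge n$ such that
\[
F_{n-1}\subseteq B(o,m_n)\qquad\text{and}\qquad C_n\exp(-c_nm_n^{\alpha_n})\le4^{-n}.
\]
Take $F_n$ from Lemma \ref{sets} and write $N=|F_n|$. Call $v$ \textit{deep} if $B(v,m_n)\subseteq F_n$. We choose the ratio $|\partial_GF_n|/N$ to be at most $1/n$, and so small that fewer than $N/n$ vertices of $F_n$ are not deep. A small ratio forces $N$ to be large, so we may also require
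\[
C_ne^{-N^{c_n}}\le4^{-n},\qquad C_n\le\min\left\{2^{-n}N,\ (\ln N)^{1/n}\right\},\qquad n^2|B(o,2m_n)|\le2^{-n}N.
\]
After applying an automorphism, $o$ is deep. The sets $F_n$ are then connected and nested, they form a F\o lner sequence, and their union is $V(G)$.

Fix $p>p_c$ and consider $n$ with $q_n\le p$. Write $L_i=L_i(G_p[F_n])$. By Lemma \ref{sets}, with probability at least $1-2^{-n}$,
\[
|L_2|\le(\ln N)^{1/\alpha_n+1/n}.
\]
The Borel--Cantelli lemma gives the second part of the theorem.

Let $Y$ count the vertices of $F_n$ whose component in $G_p$ has order at least $m_n$. Define $Y'$ in the same way using components of $G_p[F_n]$. Whether $v$ is counted by $Y$ depends only on the edges inside $B(v,m_n)$. Hence $|Y-Y'|\le N/n$ and $\operatorname{Var}Y\le N|B(o,2m_n)|$. By Chebyshev's inequality, $|Y-\E Y|\le N/n$ with probability at least $1-2^{-n}$. Also $\E Y/N\to\theta(p)$, because $m_n\to\infty$.

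By Lemma \ref{sets}, the expected number of vertices counted by $Y'$ that lie outside $L_1$ is at most $2\cdot4^{-n}N$. By Markov's inequality, with probability at least $1-2^{-n}$,
\[
Y'-2^{1-n}N\le|L_1|\le\max\{Y',m_n\}.
\]
Since $m_n\le N/n$, the Borel--Cantelli lemma shows that $|L_1|/N\to\theta(p)$ almost surely.

Finally, apply Lemma \ref{sharp}, together with Lemma \ref{iso} for $\alpha=1/2$. The probability that $F_n$ meets a finite component of $G_p$ of order at least $\theta(p)N/2$ is at most $Ne^{-c\sqrt N}$, where $c>0$ depends only on $G$ and $p$. These bounds are summable, as $N\ge2^n$. Thus, almost surely, $L_1\subseteq C_\infty$ for all large $n$.
\end{proof}

\end{document}
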